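\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Poles and real zeros of sums of sigmoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\cL{\mathcal{L}}
\def\Re{\mathop{\rm Re}\nolimits}

\begin{document}
\maketitle

\noindent{\bf Abstract.}\, The number of real zeros of a non--trivial function
$$
c_0+\sum_{j=1}^n c_j\tanh(\alpha_jx+\beta_j)
$$
is shown to be bounded by a fixed power of $2n$, with no restriction on the real
parameters. It follows that sigmoidal neural networks with one hidden layer need
exponential width to imitate certain deep networks of width two, whatever their
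weights. It follows too that the difference of two products of $m$ binomials has
only polynomially many real roots, whatever the degrees.

\section{Introduction}

The objects of this paper are the functions
\begin{equation}\label{net}
f(x)=c_0+\sum_{j=1}^n c_j\tanh(\alpha_jx+\beta_j),\qquad x\in\R,
\end{equation}
with real parameters. They are the restrictions to lines of neural networks with
one hidden layer of $n$ hyperbolic tangent or logistic units. The question
addressed is how often such a function can vanish. Multiplication by
$\prod\cosh(\alpha_jx+\beta_j)$ turns $f$ into a sum of $2^n$ exponentials, so
there are fewer than $2^n$ zeros. To our knowledge, no subexponential bound valid
for all values of the parameters has been available.

One source of the question is the comparison of deep and shallow networks.
Telgarsky \cite{Te} separated the two by counting oscillations, but his upper
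bounds require piecewise polynomial activations. Bianchini and Scarselli \cite{BS}
bounded the topological complexity of shallow arctangent networks by a polynomial
in the width, whereas their bound for the hyperbolic tangent is exponential. It
comes from Khovanskii's theory \cite{Kh}, as do the estimates of Karpinski and
Macintyre \cite{KM} and the recent zero count of Gharesifard \cite{Gh}. Lezeau and
Lotz \cite{LL} obtain bounds polynomial in the width when the slopes are rational
numbers of bounded height, in which case the problem becomes algebraic.

Another source is Koiran's real $\tau$--conjecture \cite{Ko}, which asks for a
bound polynomial in $k$, $m$ and $t$ on the number of real roots of a sum of $k$
products of $m$ polynomials with $t$ monomials each. The bound $t^{O(k^2m)}$ of
Koiran, Portier and Tavenas \cite{KPT} is exponential in $m$ already for $k=t=2$.
Logarithmic differentiation reduces this case to sums like \eqref{net}.

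It is proved here (Theorem \ref{main}) that a function \eqref{net} which is not
identically zero has at most $(2n)^C$ real zeros, where $C$ is an absolute
constant. The consequences for the two problems just described are drawn in
Section \ref{cons}. No attempt is made to obtain a reasonable value of $C$.

The proof takes place in the complex plane, where each summand of \eqref{net} has
a vertical arithmetic progression of poles. Such poles have long been used to show
that a network determines its parameters; see Albertini, Sontag and Maillot
\cite{ASM} and Fefferman \cite{Fe}. What is needed now is a quantitative statement,
namely that at every real point some derivative of $f$ of polynomially bounded
order is not too small. The parameters may occupy $n$ different scales, and an
argument which multiplied the order of the derivative by a constant at each scale
would again give an exponential bound. One must therefore work with a short range
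of orders. In such a range, a summand whose poles are widely spaced looks like a
rational function, and one whose poles are closely spaced looks like a short sum
of exponentials. These are treated in Sections \ref{finite} and \ref{size}. The
summands in between are the main difficulty. They are separated from one another
in Sections \ref{local} and \ref{cancel} by Gaussian test functions and M\"obius
inversion.

\section{The sums and their poles}\label{prelim}

For $b\in\R$ and $d>0$, put $a=2\pi/d$ and
\begin{equation}\label{poles}
\sigma(z;b,d)=\frac{\pi}{d}\coth\frac{\pi(z-b)}{d}=\sum_{m\in\Z}\frac1{z-b-imd},
\end{equation}
the series being summed symmetrically. Since $\tanh z=2\coth2z-\coth z$, it is
enough to study real functions
\begin{equation}\label{f}
f(z)=P(z)+\sum_j\gamma_j\,\sigma(z;b_j,d_j),
\end{equation}
where $P$ is a polynomial of degree at most $n$ and the sum has at most $n$ terms,
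called {\it units}. It is assumed that there is at least one unit, that the pairs
$(b_j,d_j)$ are distinct and that $\gamma_j\ne0$. Near a real point $x\neq b_j$
there is a second expansion,
\begin{equation}\label{exps}
\sigma(x+z;b_j,d_j)=\text{const}-\lambda_j\sum_{k\ge1}q_j^k\,e^{k\lambda_jz},
\end{equation}
in which
$$
\lambda_j=a_j\,\mathrm{sgn}(b_j-x),\qquad u_j=|b_j-x|/d_j,\qquad q_j=e^{-2\pi u_j}.
$$

As $n$ is only an upper bound, it may be taken larger than any absolute constant.
The letter $C$ and the implied constants are absolute. Set
$$
R=n^{2400},\qquad U=n^{100},\qquad \ell=R/n^4 .
$$
Note that $R^{O(n^2)}\le e^{n^3}$.

\begin{lemma}\label{interp}
Let $\psi$ be holomorphic, with $|\psi|\le1$, on the closed unit disc. The Hermite
interpolation polynomial of $\psi$ at $m$ nodes in $|\zeta|\le1/2$, counted with
multiplicity, has coefficients bounded by $C^m$. The same holds on the unit bidisc
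for interpolation on a product of two such sets of nodes.
\end{lemma}

\begin{proof}
By Cauchy's formula, the divided differences of order $k$ are at most $2^{k+1}$.
Insert this in Newton's formula. On the bidisc, treat one variable at a time.
\end{proof}

Units with nearly equal parameters may have huge coefficients which almost cancel,
and must be estimated together. Say that units $i$ and $j$ are linked if
$$
|b_i-b_j|+|d_i-d_j|\le R^{-3}\min(d_i,d_j),
$$
and call the connected components of this relation {\it blocks}. In each block $B$
choose a unit, and denote its parameters by $b_B$, $d_B$, and so on. For $j\in B$
we have $|b_j-b_B|+|d_j-d_B|\le2nR^{-3}d_B$. Let $\Delta_B$ be the complex bidisc
of radius $r_B=R^{-2}d_B$ about $(b_B,d_B)$, and let
$$
N_B=\max_{0\le k,l<n}\Big|\sum_{j\in B}\gamma_j
\Big(\frac{b_j-b_B}{r_B}\Big)^k\Big(\frac{d_j-d_B}{r_B}\Big)^l\Big|.
$$
By Lemma \ref{interp}, every $\psi$ holomorphic on $\Delta_B$ satisfies
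\begin{equation}\label{block}
\Big|\sum_{j\in B}\gamma_j\psi(b_j,d_j)\Big|\le C^nN_B\sup_{\Delta_B}|\psi|.
\end{equation}
In particular $N_B>0$. All upper bounds for sums over a block are obtained from
\eqref{block}, often without further comment.

Three more elementary facts will be needed. The bound on Schur polynomials in the
next proof is the one exploited by Khare and Tao \cite{KT}.

\begin{lemma}\label{extra}
Let $S(k)=\sum_{j=1}^n c_jq_j^k$ with $0<q_j\le1$, and let $0\le k_1<\dots<k_n<k$
be integers. Then $|S(k)|\le nk^{n^2}\max_i|S(k_i)|$.
\end{lemma}

\begin{proof}
After combining terms and adding terms with zero coefficients, assume
$q_1>\dots>q_n$. By Cramer's rule, $S(k)=\sum_i\pm S(k_i)D_i/D$, where
$D=\det(q_j^{k_l})$ and $D_i$ is the same determinant with the exponent $k_i$
deleted and $k$ appended. Thus $D_i/D=s_{\kappa'}(q)/s_\kappa(q)$ is a quotient of
Schur polynomials, and the partition $\kappa'$ contains $\kappa$. The expansion in
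tableaux gives
$s_{\kappa'}(q)\le s_{\kappa'}(1,\dots,1)\,q^{\kappa'}\le k^{n^2}q^{\kappa}\le k^{n^2}s_\kappa(q)$.
\end{proof}

\begin{lemma}\label{primes}
{\rm(i)} If $Y$ is large and $Y^{2/3}\le H\le Y$, then $[Y,Y+H]$ contains at least
$H/(3\log Y)$ primes.

{\rm(ii)} Let $\xi\in\R$ and $\delta>0$. At most $1+8\delta Y$ primes
$p\in[Y,2Y]$ satisfy $|p\xi-m|\le\delta$ for some integer $m$ not divisible by $p$.
\end{lemma}

\begin{proof}
Part (i) follows from Ingham's theorem \cite{In} that the number of primes in
$[Y,Y+Y^{2/3}]$ is asymptotic to $Y^{2/3}/\log Y$. In (ii), the fractions $m/p$
are distinct, hence at least $1/(4Y^2)$ apart, and lie within $\delta/Y$ of $\xi$.
\end{proof}

\begin{lemma}\label{two}
Let $\Phi$ be holomorphic on a closed bidisc of radius $r$ with real center.
Suppose that $|\Phi|\le A_1$ there and $|\Phi|\le A_0\le A_1$ at its real points.
Then $|\Phi|\le A_0(A_1/A_0)^{4\delta}$ on the concentric bidisc of radius
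$\delta r$, for $0<\delta<1$.
\end{lemma}

\begin{proof}
In a half of the unit disc, the harmonic measure of the semicircle at a point of
modulus at most $\delta$ is at most $2\delta$. Apply the two--constants theorem in
each variable.
\end{proof}

\section{Finite sums of poles and exponentials}\label{finite}

This section contains an inequality of the same kind as Tur\'an's for power sums
\cite{Tu}, adapted to a mixture of the expansions \eqref{poles} and \eqref{exps}.

A linear functional $\nu$ on the functions holomorphic on the closed unit disc is
said to have {\it order} $m$ if it annihilates the multiples of a polynomial of
degree $m$ whose roots $\zeta_i$, the {\it nodes}, lie in $|\zeta|\le1/2$. Let
$\|\nu\|$ be its norm with respect to the supremum norm. By Lemma \ref{interp},
$\|\nu\|\le C^m\max_{k<m}|\nu(\zeta^k)|$.

\begin{lemma}\label{invert}
Let $\nu$ have order $m$.

{\rm(i)} Let $\nu'(\psi)=\nu(l\psi)$, where $l$ is affine, $|l|\le A$ on the disc
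and $|l|\ge1/A$ at the nodes. Then $\|\nu\|\le(2A)^{Cm}\|\nu'\|$.

{\rm(ii)} Let $\nu'(\psi)=\nu(\alpha\psi'+\beta\psi)$. Then
$\max(|\alpha|,|\beta|)\,\|\nu\|\le(Cm)^m\|\nu'\|$.
\end{lemma}

\begin{proof}
For (i), the polynomial $Q=\big(1-\prod_i(1-l/l(\zeta_i))\big)/l$ satisfies
$\nu(\psi)=\nu'(Q\psi)$. For (ii), solve $\alpha\psi'+\beta\psi=\zeta^k$, $k<m$, by
$\psi=\beta^{-1}\sum_i(-\alpha/\beta)^i(\zeta^k)^{(i)}$ if $|\beta|\ge|\alpha|$,
and by $\psi=\alpha^{-1}\int_0^\zeta e^{\beta(t-\zeta)/\alpha}t^k\,dt$ otherwise.
\end{proof}

The $s$th Taylor coefficient of a function $F$ at the point under consideration,
here the origin, is written $[F]_s$.

\begin{proposition}\label{turan}
Let $F$ be a sum of at most $M\le R^{1/20}$ terms of the two types $c_i/(z-z_i)$,
with $z_i\ne0$, and $c_ie^{z_iz}$. Let $s_0\in[R,2R]$ be an integer and suppose
$|[F]_s|\le1$ for $|s-s_0|\le\sqrt R$. Let $T$ be a set of terms of one type for
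which $z_i=z_0(1+\zeta_i/R^2)$ with $|\zeta_i|\le1/4$. Suppose that these $z_i$
are at distance at least $R^{-5}$ from those of the other terms of that type.
Then, for all $k\ge0$,
$$
\Big|\sum_{T}c_i\zeta_i^k\Big|\le
\begin{cases}
e^{\sqrt R}\,|z_0|^{s_0}&\text{for poles, if } 1/2\le|z_0|\le2,\\
e^{\sqrt R}\,s_0!\,|z_0|^{-s_0}&\text{for exponentials, if } R/2\le|z_0|\le2R.
\end{cases}
$$
\end{proposition}

\begin{proof}
Consider the operator
\begin{equation}\label{L}
\cL=\prod_\lambda\Big(\frac{\partial_z-\lambda}{1+|\lambda|}\Big)^M\circ
\prod_p\frac{z-p}{1+|p|},
\end{equation}
where $p$ and $\lambda$ run over the poles and exponents of the terms outside $T$.
It maps the sum of these terms to a polynomial of degree less than $M$. It has at
most $2M^2$ factors. Each multiplies a bound for the Taylor coefficients by at
most $3R$, and shortens the range of indices by at most one. Hence the sum $F_T$
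of the terms in $T$ satisfies $|[\cL F_T]_s|\le R^{O(M^2)}$ for
$0\le s-s_0\le2M^3$.

Associate with $F_T$ the functional $\nu(\psi)=\sum_Tc_i\psi(z_i)$, regarded as
acting in the variable $\zeta$, where $Z=z_0(1+\zeta/R^2)$ is the argument of
$\psi$. For poles, $\nu(\psi)$ is the sum of the residues of $F_T\psi$. For
exponentials, $F_T(z)=\nu(e^{Zz})$. In either case, the factors of $\cL$ act on
$\nu$ as in Lemma \ref{invert}, with $A\le R^7$ or
$\max(|\alpha|,|\beta|)\ge1/2$. An operation of type (ii) raises the multiplicity
of each node by one, so all the orders are at most $2M^3$. The functional
$\tilde\nu$ associated with $\cL F_T$ therefore satisfies
$\|\nu\|\le R^{O(M^5)}\|\tilde\nu\|$.

Finally, $[\cL F_T]_s$ equals $-\tilde\nu(Z^{-s-1})$ for poles and
$\tilde\nu(Z^s)/s!$ for exponentials. Put $\omega=z_0/Z$, $s_1=s_0+1$ in the first
case and $\omega=Z/z_0$, $s_1=s_0$ in the second. For $k<2M^3$, apply Lemma
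\ref{interp} to $\zeta^k\omega^{-s_1}$ in the variable $R^2(\omega-1)$. This gives
$\|\tilde\nu\|\le R^{O(M^3)}\max_{0\le i<2M^3}|\tilde\nu(\omega^{s_1+i})|$. Since
$M^5\le R^{1/4}$, the result follows.
\end{proof}

\section{The size of the high derivatives}\label{size}

Fix a real point $x$ different from all the $b_j$. For $Y>0$, write
$Y^+=(1+\frac1{4n})Y$. Let $U_1$ be the first of the numbers $(1+\frac1{4n})^iU$,
$0\le i\le n$, for which $(U_1,U_1^+)$ contains no $u_j$. Define $U_2$ in the same
way, starting from $R/(1000U)$ in place of $U$.

\begin{definition}
A unit is {\rm near} if $u_j\le U_1$, {\rm middle} if $U_1^+\le u_j\le U_2$, and
{\rm far} if $u_j\ge U_2^+$.
\end{definition}

Because of the gaps, all the units of a block are of the same kind. Let
$$
K=\Big\lceil\Big(1+\frac1{8n}\Big)\frac{R}{2\pi U_2^+}\Big\rceil,\qquad
q=e^{-2\pi U_2^+}.
$$
Then $79U\le K\le161U$ and
\begin{equation}\label{K}
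2\pi KU_2\le\Big(1-\frac1{10n}\Big)R.
\end{equation}
From now on $R\le s\le R+R/n^2$. The choice of $K$ ensures that
\begin{equation}\label{ratio}
q\Big(\frac{k+1}k\Big)^{s+n^2}\le\exp\Big(-\frac{R}{16nK}\Big)\le\frac12
\qquad\text{for } k\ge\Big(1-\frac1{20n}\Big)K.
\end{equation}

The {\it head} of $f$ is the sum of the terms $|m|<K$ of \eqref{poles} for the near
units and of the terms $k<K$ of \eqref{exps} for the far units, each multiplied by
its $\gamma_j$. It has at most $M=2nK\le R^{1/20}$ terms. The remaining terms of
these units form the {\it tail}.

The far units are regrouped according to $\lambda_j$ alone. Link two of them if
$|\lambda_i-\lambda_j|\le R^{-3}\min(a_i,a_j)$, and call the components
{\it groups}. In each group $\Gamma$ choose a unit, with exponent $\lambda_\Gamma$,
write $\lambda_j=\lambda_\Gamma(1+\zeta_j/R^2)$, and put
$$
G_\Gamma(k)=\max_{0\le l<n}\Big|\sum_{j\in\Gamma}\gamma_j\lambda_jq_j^k\zeta_j^l\Big|,
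\qquad N_\Gamma=\max_{0\le i<n}q^{-i}G_\Gamma(K+i).
$$
The pairs $(q_j,\zeta_j)$ are distinct, so $N_\Gamma>0$. Define
\begin{align*}
W_B(s)&=e^{R/n^3}N_B\,|b_B-x+iKd_B|^{-s-1}&&\text{for near blocks},\\
W_B(s)&=N_B\,|b_B-x|^{-s-1}&&\text{for middle blocks},\\
W_\Gamma(s)&=e^{R/n^3}N_\Gamma\,\frac{|K\lambda_\Gamma|^s}{R!\,R^{s-R}}&&\text{for groups},
\end{align*}
and let $W(s)$ be the largest of these numbers.

\begin{lemma}\label{upper}
The sum of the units of a middle block $B$ contributes at most $R^{O(n)}W_B(s)$ to
$|[f]_s|$. The tail contributes at most $R^{O(n^2)}e^{-R/n^3}W(s)$. The terms
$k\ge K+R^2$ of the far units contribute at most $2^{-R^2}W(s)$.
\end{lemma}

\begin{proof}
The term $m$ of \eqref{poles} has the Taylor coefficient $-(b-x+imd)^{-s-1}$. For
the terms in question, $b-x+imd$ varies on $\Delta_B$ by a factor $1+O(R^{-2})$.
Summation over $m$ and \eqref{block} give the bounds for the near and middle
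blocks. By Lemma \ref{interp}, the $k$th terms of a group contribute at most
$C^nG_\Gamma(k)|k\lambda_\Gamma|^s/s!$. Lemma \ref{extra}, applied to the numbers
$q_j/q$, gives $G_\Gamma(k)\le nk^{n^2}q^{k-K}N_\Gamma$ for $k\ge K$. Now sum over
$k$ by means of \eqref{ratio}, noting that $s!\ge R!\,R^{s-R}$.
\end{proof}

The central result is a bound in the opposite direction.

\begin{theorem}\label{lower}
For every real $x$ different from the $b_j$, there is an integer $s$ with
$R\le s\le R+R/n^2$ such that $|f^{(s)}(x)|/s!\ge e^{-R}W(s)$.
\end{theorem}

The proof occupies the rest of this section and the next two, where it is assumed
that the conclusion fails at $x$. The function $\log W$ is the maximum of at most
$n$ affine functions of $s$. Hence there is an integer $s_0$ such that one block or
group, the {\it dominant} one, attains the maximum on an interval
$|s-s_0|\le9\ell$ contained in $[R,R+R/n^2]$. Everything is covariant under the
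replacement of $f(z)$ by $Af(x+\varrho z)$ with $A$ and $\varrho$ real and
non--zero. It may thus be arranged that $x=0$ and
\begin{equation}\label{normal}
W(s)=1,\qquad|[f]_s|<e^{-R}\qquad\text{for }|s-s_0|\le9\ell .
\end{equation}

\begin{proposition}\label{edges}
The dominant block or group is a middle block.
\end{proposition}

\begin{proof}
By \eqref{normal} and Lemma \ref{upper}, the Taylor coefficients of the head are at
most $R^{O(n)}$ for $|s-s_0|\le9\ell$. Suppose that a near block $B$ or a group
$\Gamma$ is dominant. For each unit $i$, put $\xi_i=d_B/d_i$ in the first case and
$\xi_i=\lambda_\Gamma/\lambda_i$ in the second. By Lemma \ref{primes}, there are
at least $2n$ primes $p$ with
$$
\Big(1-\frac1{20n}\Big)K\le p\le\Big(1-\frac1{40n}\Big)K
$$
such that $|p\xi_i-m|\le1/R$ implies $p\mid m$, for all $i$ and $m\in\Z$. For such
a prime, let $T$ consist of the terms of index $p$ of the units of $B$ or $\Gamma$.

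The normalization gives $|b_B+iKd_B|=1$, respectively $K|\lambda_\Gamma|=R$. If the
pole or exponent of a head term, with index $m$ and from unit $i$, were within
$R^{-5}$ of one of those of $T$, then $m>0$ and $|p\xi_i-m|\le1/R$. Since $m<K<2p$,
it would follow that $m=p$, and then unit $i$ would be linked to a unit of $B$ or
$\Gamma$. Thus the term belongs to $T$, and Proposition \ref{turan} applies, with
$z_0=b_B+ipd_B$ or $z_0=p\lambda_\Gamma$.

In the first case, $N_B=e^{-R/n^3}$ and $|z_0|^2\le1-1/(50n)$. Consequently
$$
\Big|\sum_{j\in B}\gamma_j\Big(\frac{b_j-b_B}{r_B}+ip\,\frac{d_j-d_B}{r_B}\Big)^k\Big|
\le R^{O(n)}e^{\sqrt R}e^{-R/(100n)},\qquad k\le2n-2 .
$$
The sum is a polynomial in $p$ of degree at most $k$. Lagrange interpolation at our
primes bounds its coefficients, and gives $N_B\le e^{-R/(200n)}$, a contradiction.

In the second case, $N_\Gamma R^R/R!=e^{-R/n^3}$, and the proposition gives
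$$
G_\Gamma(p)\,(pR/K)^{s_0}/s_0!\le R^{O(n)}e^{\sqrt R}.
$$
By Lemma \ref{extra}, one of our primes has
$N_\Gamma\le R^{O(n^2)}q^{K-p}G_\Gamma(p)$. By \eqref{ratio},
$q^{K-p}(K/p)^{s_0}\le e^{-R/(640n^2)}$. Also
$s_0!\le R!\,R^{s_0-R}e^{R/n^4}$. Together these yield
$N_\Gamma R^R/R!\le e^{-R/(700n^2)}$, again a contradiction.
\end{proof}

\section{Localization near a line of poles}\label{local}

After a reflection, the dominant block $B_0$ has $b_{B_0}=1$ and $N_{B_0}=1$. Write
$\eps=b-1$, $\eps_j=b_j-1$, and set $\eta=n^{-7}$ and $\rho=n^{-9}$. By
\eqref{normal}, every middle block has $N_B\le|b_B|^{s+1}$ for all real $s$ with
$|s-s_0|\le9\ell$. Therefore
\begin{align}
W_B(s)&\le\exp\big(-\ell\,\big|\log|b_B|\big|\big)&&\text{if }|s-s_0|\le8\ell,\label{drop}\\
N_Be^{-\omega\eps_B}&\le2e^{-2\ell|\eps_B|}&&\text{if }|\omega-s_0|\le7\ell,\ |\eps_B|\le2\rho.\label{mass}
\end{align}
The {\it core} consists of the middle blocks with $\ell|\eps_B|\le n^6$. In the
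variable $t$ defined by $z=1+it$, its poles are the points $md_j-i\eps_j$. They are
tested by means of
$$
S(\phi)=\sum_{j\in\mathrm{core}}\gamma_j\sum_{m\in\Z}\phi(md_j-i\eps_j),\qquad
\phi_{\omega,t_0}(t)=e^{-i\omega t-4R(t-t_0)^2}.
$$
In the core, $|\eps_B|\le n^{10}/R$, $N_B\le e^{Cn^{10}}$ and $1/R\le d_B\le1$.
Thus \eqref{block} gives, for all real $\omega$ and $t_0$,
\begin{equation}\label{crude}
|S(\phi_{\omega,t_0})|\le\exp\big(Cn^{10}(1+\omega^2/R^2+t_0^2)\big).
\end{equation}

\begin{definition}
A real pair $(\omega,t_0)$ is {\rm clear} if $|\omega-s_0|\le6\ell$,
$|t_0|\le4\eta$, and $|\omega-\lambda|\ge R^{5/6}$ and $|1+it_0-p|\ge R^{-1/6}$ for
all exponents $\lambda$ and poles $p$ of the head.
\end{definition}

\begin{proposition}\label{clear}
If $(\omega,t_0)$ is clear, then $|S(\phi_{\omega,t_0})|\le e^{-n^5/2}$.
\end{proposition}

\begin{proof}
Let $g$ be the rational function formed from the terms $|m|\le1/d_B$ of
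\eqref{poles} for the middle blocks with $\big|\log|b_B|\big|\le\rho$. Let $\cL$ be
the operator \eqref{L} formed with all the poles and exponents of the head, and
put $G=\cL g$. Since $\cL$ maps the head to a polynomial of degree less than $M$,
it follows from \eqref{normal}, \eqref{drop} and Lemma \ref{upper} that
\begin{equation}\label{window}
|[G]_s|\le e^{-R/(2n^{13})}\qquad\text{for }|s-s_0|\le7\ell .
\end{equation}
(The terms $|m|>1/d_B$ which were left out have coefficients $O(e^{-R/4})$.) The
blocks in $g$ have $N_B\le e^{2R\rho}$. Hence $|G(z)|\le e^{3R\rho}(1+|z|)^M$
whenever $\big||\Re z|-1\big|\ge3\rho$.

Write $G=G_-+G_0+G_+$, where $G_-$ and $G_0$ are the parts of the Taylor series
with $s<s_0-7\ell$ and $|s-s_0|\le7\ell$. Put $\xi_0=\ell/(14R)$. Cauchy's
inequalities on $|z|=1-3\rho$ show that
\begin{align*}
|G-G_-|&\le e^{CR\rho}|z|^{s_0-7\ell}\quad\text{on }\Re z=1+\xi_0,\\
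|G_+|&\le e^{CR\rho}|z|^{s_0+7\ell}\quad\text{on }\Re z=1-\xi_0 .
\end{align*}
For the second bound, sum the series when $|z|\le1-4\rho$, and estimate $G$ and
$G_-+G_0$ separately elsewhere.

Let $D=2M^2n^5$. For a polynomial $H=\sum h_kv^k$ of degree at most $D$, put
$\|H\|=\sum|h_k|D^k$, so that $|H(v)|\le\|H\|e^{|v|^2/2}$. Define
$$
\psi_H(z)=H(v)\,\phi_{\omega,t_0}(t),\qquad z=1+it,\quad v=2\sqrt R\,(t-t_0).
$$
For real $\xi$ and $y$,
\begin{equation}\label{psi}
|\psi_H(1+\xi+iy)|\le\|H\|\exp\big(-\omega\xi+6R\xi^2-2R(y-t_0)^2\big).
\end{equation}
For $0\le s\le2R$ we have $|1+\xi+iy|^s\le\exp(s\xi+R\xi^2+Ry^2)$, and so
$$
\int_{\Re z=1+\xi}|z|^s|\psi_H|\,|dz|\le C\|H\|\exp\big((s-\omega)\xi+7R\xi^2+2Rt_0^2\big).
$$
Integrate $G\psi_H$ over the boundary of the strip $|\Re z-1|<\xi_0$. The
polynomial $G_-$ contributes nothing. The contributions of $G-G_-$ on the right and
of $G_+$ on the left are at most $\|H\|e^{-R/(30n^8)}$. The integral of
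$G_0\psi_H$ on the left may be moved to $\Re z=1$ and estimated by \eqref{window}.
The residue theorem then gives
\begin{equation}\label{res}
|\Sigma(\cL^t\psi_H)|\le\|H\|\,e^{-R/n^{14}}.
\end{equation}
Here $\cL^t$ is the formal transpose of $\cL$, and $\Sigma(\psi)$ is the sum of
the residues of $g\psi$ in the strip.

It remains to remove $\cL^t$. In terms of $H$, the factors $z-p$ and
$-\partial_z-\lambda$ act as
$$
(1+it_0-p)+\frac{iv}{2\sqrt R}\qquad\text{and}\qquad
(\omega-\lambda)+2i\sqrt R\,(\partial_v-2v).
$$
As long as degrees do not exceed $D$, the operators $v$ and $\partial_v$ have norms
at most $D$ and $1$. Since $(\omega,t_0)$ is clear, it follows that
$\cL^t\psi_H=\Xi\,\psi_{(1+E)H}$, where $\Xi$ is a number with
$|\Xi|\ge R^{-2M^2}$, and $E$ raises degrees by at most $2M^2$ and has norm
$O(M^2DR^{-1/3})\le1/e$. Take $H=\sum_{k<n^5}(-E)^k1$. Then $\|H\|\le2$ and
$\|(1+E)H-1\|\le e^{-n^5}$.

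By \eqref{mass} and \eqref{psi}, a block contributes at most
$R^{O(n)}e^{-\ell|\eps_B|}\|H_1\|$ to $\Sigma(\psi_{H_1})$, for any $H_1$ of degree
at most $D$. This and \eqref{res} give $|\Sigma(\psi_1)|\le R^{O(n)}e^{-n^5}$. By
the same bound, the blocks outside the core contribute at most $R^{O(n)}e^{-n^6}$.
Restoring the terms $|m|>1/d_B$ of the core costs $O(e^{-R})$.
\end{proof}

\section{Cancellation between progressions of poles}\label{cancel}

Proposition \ref{clear} says that the progressions of poles in the core nearly
cancel. It is now shown that they cannot. A quantity is called {\it negligible} if
it is $O(e^{-n^4})$.

The first step is to select a place where the core is strongest. Let
$w=n^{149}/R$. For $y\in\R$, put $v=(\log d-y)/w$ and
$$
\chi=\exp\big(-(s_0+\ell\alpha)\eps-i(\eta s_0w+\beta)v-v^2\big),\qquad
V(y,\alpha,\beta)=\sum_{j\in\mathrm{core}}\gamma_j\chi_j,
$$
the subscript $j$ denoting evaluation at $(\eps_j,d_j)$. A block of the core is
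{\it active} at $y$ if $|v_B|\le n^6$.

\begin{lemma}\label{select}
There are $\alpha_0,\beta_0\in[-\frac12,\frac12]$, $y_0\in\R$ and
$N\ge e^{-3n^3}$ such that, for $(\alpha,\beta)=(\alpha_0,\beta_0)$, the following
hold.

{\rm(i)} $|V(y)|\le Ne^{y/2}$ for all $y$, with equality at $y_0$. Some block is
active at $y_0$.

{\rm(ii)} If $A(\eps,v)$ is holomorphic and $|A|\le1$ for
$|\ell\eps|,|v|\le n^{13}$, then for every $y$ the sum of
$\gamma_j\chi_jA(\eps_j,v_j)$ over the blocks active at $y$ is $O(Ne^{y/2})$.
\end{lemma}

\begin{proof}
By \eqref{block} and \eqref{mass}, a block contributes at most
$R^{O(n)}e^{-v_B^2/4}$ to $e^{-y/2}V$ for complex $|\alpha|,|\beta|\le3$.

For a lower bound, take $y=\log d_{B_0}$ and $\alpha=\beta=0$. Apply Lemma
\ref{interp}, in the variables $\eps$ and $\log d$, to the quotient by $\chi$ of
the monomial realizing $N_{B_0}=1$. This provides a polynomial $P_1(\ell\eps,v)$
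of degree at most $2n$, with coefficients $R^{O(n)}$, such that
$|\sum_{B_0}\gamma_j\chi_jP_1|=1$. Put $\zeta=\eps+iwv$. If $j\in B_0$ and $k$ is
a unit of the core outside $B_0$, then $|\zeta_j-\zeta_k|\ge R^{-5}$. The polynomial
$$
P_2=\prod_{k}\Big(1-\prod_{j\in B_0}\Big(1-\frac{\zeta-\zeta_k}{\zeta_j-\zeta_k}\Big)\Big)
$$
equals $1$ on $B_0$ and $0$ on the rest of the core. The sum of
$\gamma_j\chi_jP_1P_2$ over the core has modulus one. It is a combination, with
coefficients $R^{O(n^2)}$, of derivatives of $V$ in $(\alpha,\beta)$ of order
$O(n^2)$. By Cauchy's inequalities and Lemma \ref{two} with $\delta=1/8$, it
follows that $|V|\ge R^{-O(n^2)}$ at some real point with
$|\alpha|,|\beta|\le1/n$.

Now maximize $e^{-y/2}|V|\,e^{-n^4(|\alpha|+|\beta|)}$ over $\R\times[-1,1]^2$. The
maximum is at least $e^{-3n^3}$, and so is attained at a point with
$|\alpha_0|+|\beta_0|\le4/n$. Let $N$ be the value of $e^{-y/2}|V|$ there. This
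gives (i), since inactive blocks make negligible contributions.

For all $y$, we have $e^{-y/2}|V|\le e^2N$ at the real points of the bidisc of
radius $n^{-4}$ about $(\alpha_0,\beta_0)$. By Lemma \ref{two},
$e^{-y/2}|V|\le CN$ on the complex bidisc of radius $n^{-7}$. Hence
$$
\Big|\sum_{\mathrm{core}}\gamma_j\chi_j(\ell\eps_j)^kv_j^l\Big|
\le C\,k!\,l!\,n^{7(k+l)}Ne^{y/2}.
$$
Apply this to the terms $k,l<n^5$ of the Taylor series of $A$, whose coefficients
are at most $n^{-13(k+l)}$. The total is $O(Ne^{y/2})$. The contribution of these
terms from the inactive blocks is negligible, as is that of the Taylor remainder
from the active blocks. Since $e^{y/2}\ge1/R$ if any block is active, (ii) follows.
\end{proof}

Fix $(\alpha,\beta)=(\alpha_0,\beta_0)$ and put $\omega_0=s_0+\ell\alpha_0$,
$\tau=\eta s_0+\beta_0/w$ and $d_0=e^{y_0}$. Then
$\chi=\exp(-\omega_0\eps-i\tau wv-v^2)$ and $w\tau\sim n^{142}$. Since a block is
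active at $y_0$,
\begin{equation}\label{d0}
(1-n^{-2})U_1^+\le1/d_0\le(1+n^{-2})U_2 .
\end{equation}

There are two cases, which are exchanged by Poisson's formula. For a Gaussian
$\phi(t)=\int\hat\phi(\lambda)e^{-i\lambda t}\,d\lambda$, this reads
\begin{equation}\label{poisson}
\sum_m\phi(md-i\eps)=a\sum_m\hat\phi(ma)\,e^{-ma\eps}.
\end{equation}

{\it Case I: $d_0\ge R^{-1/2}$.} Put $h_j=d_j$, $h_0=d_0$, $X_0=\tau/\omega_0$ and
$$
\phi_X(t)=\exp\big(-i\tau t/X-(t/X-1)^2/w^2\big),\qquad\Psi(h)=e^{-i\tau}V(\log h).
$$

{\it Case II: $d_0<R^{-1/2}$.} Put $h_j=a_j$, $h_0=2\pi/d_0$, $X_0=\omega_0$ and
$$
\hat\phi_X(\lambda)=\exp\big(i\tau\lambda/X-(\lambda/X-1)^2/w^2\big),\qquad
\Psi(h)=he^{i\tau}V\big(\log(2\pi/h)\big).
$$

In both cases, write $h_j^*=2\pi/h_j$ and $X^*=\tau/X$. Then
\begin{equation}\label{Psi}
n^{92}\le X_0/h_0\le\sqrt R,\qquad|\Psi(h)|\le CNh^{1/2},\qquad
|\Psi(h_0)|\ge Nh_0^{1/2}.
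\end{equation}
Set $\theta=n^{-30}$ and $\kappa=n^{-135}$.

\begin{lemma}\label{choose}
For each integer $1\le r\le n^{120}$ there is a prime $p$ such that $X=ph_0/r$ lies
in $[X_0,(1+\theta)X_0]$ and, for every unit $j$ of $f$,

{\rm(a)} $|mh_j^*/X^*-1|>2\kappa$ for all integers $1\le m\le2n^{101}$;

{\rm(b)} if $m\in\Z$ and $|X/h_j-m|\le R^{-1/10}$, then $p\mid m$.
\end{lemma}

\begin{proof}
Let $Y=rX_0/h_0\ge n^{92}$. By Lemma \ref{primes}(i), there are at least
$\theta Y/(3\log R)$ candidates. By Lemma \ref{primes}(ii), condition (b) excludes
at most $n(1+8R^{-1/10}Y)$ of them. If (a) fails for unit $j$, the integer
$mp\le4n^{101}Y$ is within a factor $1\pm2\kappa$ of $\tau r/(h_0h_j^*)$. There are
$O(1+n^{-34}Y)$ such integers, each with $O(\log R)$ prime factors. Summing over
$j$, one sees that some candidates remain.
\end{proof}

\begin{lemma}\label{small}
For $X$ as in Lemma \ref{choose}, $S(\phi_X)$ is negligible.
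\end{lemma}

\begin{proof}
By the Gaussian integral, $\phi_X$ is a superposition over $\xi\in\R$ of the
functions $\phi_{\omega,t_0}$ with
$$
(\omega,t_0)=\big((1+\xi)X^*,X\big)\ \text{ in Case I},\qquad
(\omega,t_0)=\big(X,(1+\xi)X^*\big)\ \text{ in Case II}.
$$
The density is bounded by $R^{O(1)}\exp(-w^2\tau^2\xi^2/4)$. Since
$w\tau\kappa\sim n^7$, the part $|\xi|>\kappa$ is negligible by \eqref{crude}. In
view of Proposition \ref{clear}, it suffices to check that the pairs with
$|\xi|\le\kappa$ are clear. They have $|\omega-s_0|\le6\ell$ and $t_0\sim\eta$.
Condition (a) keeps $(1+\xi)X^*$ at distance at least $\kappa X^*$ from the
exponents of the head in Case I, and from the imaginary parts of its poles in
Case II. This is more than is required.

Suppose, in Case I, that a pole $b_j+imd_j$ of the head is within $R^{-1/6}$ of
$1+iX$. Then $m\ge1$ and $d_j\ge\eta/(2K)$, so (b) gives $p\mid m$. Thus
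$d_j\le(1+n^{-2})d_0$, and \eqref{d0} yields $u_j\ge(1-O(n^{-2}))U_1^+>U_1$. But
unit $j$ is near.

Suppose, in Case II, that an exponent $ka_j$ of the head is within $R^{5/6}$ of
$X$. Then $a_j\ge R/(2K)$, so (b) gives $p\mid k$, and $a_j\le(1+n^{-2})h_0$. By
\eqref{d0} and \eqref{K}, $ka_j\le(1-\frac1{11n})R$. This is impossible because
$X\ge R$.
\end{proof}

A block will be said to be {\it active for} $h$ if it belongs to the core and
$|\log(h_B/h)|\le n^6w$. This means that it is active at the value of $y$ occurring
in $\Psi(h)$. Let $\mathcal Q$ be the set of integers $1\le k\le n^{120}$ such that
some block is active for $h_0/k$. Then $1\in\mathcal Q$. Each block accounts for at
most one $k$, so $\mathcal Q$ has at most $n$ elements.

\begin{lemma}\label{expand}
For $r$ and $X$ as in Lemma \ref{choose},
$$
S(\phi_X)=\sum_{k\in\mathcal Q,\ r\mid k}\Psi(h_0/k)+O\big(n^{-11}Nh_0^{1/2}\big).
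$$
\end{lemma}

\begin{proof}
Call the left side of \eqref{poisson} the direct series in Case I, and the right
side the direct series in Case II. The other side is the dual series. By
\eqref{block}, the $m$th terms of these series, multiplied by $\gamma_j$ and summed
over a block $B$ of the core, are bounded respectively by
$$
\exp\Big(Cn^{10}-\frac{(mh_B/X-1)^2}{2w^2}\Big)\quad\text{and}\quad
\exp\Big(Cn^{10}-\frac{w^2\tau^2(mh_B^*/X^*-1)^2}{8}\Big).
$$
Choose $\bar h$ between $\pi n^{101}/X^*$ and $2\pi n^{101}/X^*$ so that
$|\log(h_j/\bar h)|\ge1/(4n)$ for all $j$.

For the blocks with $h_B<\bar h$, use the dual series. They have
$h_B^*>X^*/n^{101}$, so (a) holds for all $m\in\Z$. Their contribution is
negligible.

For the blocks with $h_B>\bar h$, use the direct series. The terms for which $B$ is
not active for $X/m$, including those with $m\le0$, have a negligible sum. Let
$\mathcal M$ be the set of $m\ge1$ such that one of these blocks is active for
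$X/m$. It has at most $n(1+3n^6wX/\bar h)=O(n^{48})$ elements. For
$m\in\mathcal M$, all blocks active for $X/m$ have $h_B>\bar h$, by the choice of
$\bar h$.

Fix $m\in\mathcal M$, and let $v$ correspond to $h=X/m$. In Case I,
$md/X=e^{wv}$, and the $m$th term is $e^{-i\tau}\chi e^{\Theta}$ with
$$
\Theta=-(X^*-\omega_0)\eps-i\tau(e^{wv}-1-wv)+v^2-\Big(\frac{e^{wv}-1-i\eps/X}{w}\Big)^2 .
$$
In Case II, $ma/X=e^{-wv}$, and the $m$th term is $(X/m)e^{i\tau}\chi e^\Theta$ with
$$
\Theta=-(Xe^{-wv}-\omega_0)\eps-wv+i\tau(e^{-wv}-1+wv)+v^2-\Big(\frac{e^{-wv}-1}{w}\Big)^2 .
$$
For $|\ell\eps|,|v|\le n^{13}$, the first term of $\Theta$ is $O(\theta n^{17})$
and the rest is $O(n^{-100})$. So $|e^\Theta-1|\le n^{-12}$, and Lemma
\ref{select}(ii) shows that, up to a negligible error,
$$
S(\phi_X)=\sum_{m\in\mathcal M}\Big(\Psi(X/m)+O\big(n^{-12}N(X/m)^{1/2}\big)\Big).
$$

By \eqref{Psi}, the terms with $X/m<h_0/n^{120}$ add up to
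$O(n^{48-60}Nh_0^{1/2})$. Any other $m\in\mathcal M$ is at most $2n^{120}\sqrt R$,
so an active block has $|X/h_B-m|\le2n^6wm\le R^{-1/10}$. By (b), $p\mid m$. Hence
$X/m=h_0/k$, where $k=rm/p$ is a multiple of $r$ belonging to $\mathcal Q$.
Conversely, every such $k$ arises from $m=pk/r$, and this $m$ lies in $\mathcal M$
because $h_0/n^{120}>2\bar h$.
\end{proof}

The proof of Theorem \ref{lower} can now be finished. Let $\mathcal D$ be the set
of divisors of elements of $\mathcal Q$. An integer $k$ has $O(k^{1/20})$ divisors,
so $\mathcal D$ has $O(n^7)$ elements. With $\mu$ the M\"obius function, Lemmas
\ref{small} and \ref{expand} give
$$
\Psi(h_0)=\sum_{r\in\mathcal D}\mu(r)\sum_{k\in\mathcal Q,\ r\mid k}\Psi(h_0/k)
=O\big(n^{-4}Nh_0^{1/2}\big).
$$
For large $n$, this contradicts \eqref{Psi}. \qed

\section{The number of real zeros}

Theorem \ref{lower} makes it possible to replace $f$ by functions whose zeros can
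be counted. Recall that a non--zero real function $\sum_iP_i(x)e^{\mu_ix}$, with
real $\mu_i$ and polynomials $P_i$, has fewer than $\sum_i(1+\deg P_i)$ real zeros
\cite[Part V, Problem 75]{PS}.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $n\ge1$, let $f$
be a function of the form \eqref{net} or \eqref{f} with arbitrary real parameters,
and let $0\le k\le n$. Then $f^{(k)}$ either vanishes identically or has at most
$(2n)^C$ distinct real zeros.
\end{theorem}

\begin{proof}
As explained in Section \ref{prelim}, it suffices to treat \eqref{f} with $n$
large and at least one unit. Cut the line at the points $x$ where some $u_j$ is an
integer in $[0,R]$, or is one of the numbers $(1+\frac1{4n})^iU$ or
$(1+\frac1{4n})^iR/(1000U)$ with $0\le i\le n+1$. There result $O(nR)$ open
intervals. On each such interval $J$, the numbers $U_1$, $U_2$ and $K$, the kinds
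of the units and the groups do not depend on $x$.

Define an approximation $g$ to $f$ on $J$ as follows. For a far unit, keep the
terms $k<K+R^2$ of \eqref{exps}; these are real exponentials in $x$. For a near or
middle block $B$, keep the terms $m=0$ of \eqref{poles}, and replace the rest by
its Taylor polynomial of degree $R^2$ at the midpoint of $J$.

For such a block, $J$ has length at most $d_B$. By \eqref{block}, the rest in
question is holomorphic and bounded by $C^nN_B/d_B$ on the disc of radius $0.9d_B$
about the midpoint. The error in its $s$th Taylor coefficient at a point of $J$ is
therefore at most $C^nN_B(7/9)^{R^2}(6/d_B)^{s+1}$. On the other hand,
$W_B(s)\ge N_B(2Rd_B)^{-s-1}$. Together with Lemma \ref{upper}, this gives
\begin{equation}\label{approx}
|[f-g]_s|\le e^{-2R}W(s)\qquad\text{for }x\in J,\quad R\le s\le R+R/n^2 .
\end{equation}

The function $W(s)$ of $x$ is the largest of at most $n^3$ quantities, each of
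whose squares is either a rational function or the square of a real exponential
sum with at most $n$ terms. Let $\Sigma_s$ be the sum of these squares, so that
$W(s)^2\le\Sigma_s\le n^3W(s)^2$, and put
$$
\Phi_s(x)=\big(g^{(s)}(x)/s!\big)^2-e^{-3R}\,\Sigma_s(x).
$$
By Theorem \ref{lower} and \eqref{approx}, at every point of $J$ some $\Phi_s$ is
positive. By \eqref{approx} again, $f^{(s)}\ne0$ wherever $\Phi_s>0$.

After its denominators are cleared, $\Phi_s$ is a sum of $O(n^2R^4)$ real
exponentials with polynomial coefficients of degree $O(R^2)$. So it vanishes
identically or has $O(n^2R^6)$ zeros. Cutting $J$ at these zeros for all $s$
produces $O(R^7)$ intervals. On each of them some $\Phi_s$ is positive throughout,
so that $f^{(s)}$ has no zero and, by Rolle's theorem, $f^{(k)}$ has at most $2R$.
With the cutting points included, the total is $O(nR^9)\le n^{24000}$.
\end{proof}

\section{Some consequences}\label{cons}

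The logistic function is $\frac12+\frac12\tanh(x/2)$. Theorem \ref{main} therefore
bounds by a power of $2n$ the number of modes of any mixture of $n$ logistic
densities. By Rolle's theorem, it does the same for the zeros of a linear
combination of $n$ softplus functions $\log(1+e^{\alpha_jx+\beta_j})$.

The oscillation count of \cite{Te} now applies to sigmoidal networks with
unrestricted weights.

\begin{corollary}
There is a constant $c>0$ such that the following holds for all large $k$. Some
hyperbolic tangent network $F_k$, with $k$ hidden layers of two units each,
satisfies
$$
\int_{-1}^1|F_k-f|\,dx\ge\frac17
$$
for every function \eqref{net} with $n\le2^{ck}$.
\end{corollary}

\begin{proof}
As $h\to0$, the quotient
$\big(\tanh(1+hx)+\tanh(1-hx)-2\tanh1\big)/\big(h^2\tanh''(1)\big)$ tends to $x^2$
locally uniformly. The Chebyshev polynomial $T$ of degree $2^k$ is the $k$th
iterate of $2x^2-1$. Hence there is a network $F_k$ of the stated shape with
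$|F_k-T|\le1/100$ on $[-1,1]$.

The interval $[-\frac12,\frac12]$ contains at least $2^k/6-2$ non--overlapping
pairs of adjacent intervals between consecutive zeros of $T$. On each of these
intervals, the integral of $|T|$ is at least $\sqrt3\,2^{-k}$. If $c$ is small,
$f$ changes sign at most $2^k/20$ times, and so keeps its sign on at least $2^k/10$
of the pairs. On one interval of each such pair, $|f-T|\ge|T|$. Thus
$\int|f-T|\ge\sqrt3/10$, and the claim follows.
\end{proof}

The next statement is the case $k=t=2$ of the question in \cite{Ko}.

\begin{corollary}
Let each of $F$ and $G$ be a product of $m$ real polynomials having at most two
monomials. If $F\ne G$, then $F-G$ has at most $(2m)^{C}$ distinct real roots,
where $C$ is an absolute constant.
\end{corollary}

\begin{proof}
The result is clear if $F$ and $G$ are proportional. Otherwise, put $x=\pm e^t$.
The logarithmic derivative in $t$ of each factor is a constant plus a multiple of
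the hyperbolic tangent or cotangent of a real affine function. Thus
$\frac{d}{dt}\log|F/G|$ is a non--zero constant or a function \eqref{f} with at
most $4m$ units. The product $FG$ vanishes for at most $2m$ values of $t$. Between
two roots of $F-G$ lying in the same complementary interval, this derivative has a
zero. Theorem \ref{main} completes the proof.
\end{proof}

The exponent obtained above is surely far from the truth, and the correct order of
growth is not determined here. Nor does the argument bound the Betti numbers of the
level sets of networks with several inputs, or the number of zeros of networks with
two or more hidden layers.

\end{document}
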